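\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\p}{\partial}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for supercritical 2D Boussinesq equations]
{Finite-time blow-up for the 2D Boussinesq equations with algebraically supercritical velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the generalized 2D Boussinesq--Navier--Stokes system of Chae and Wu, in which the dissipation is $\Lambda\omega$ and the stream function solves $\Delta\psi=\Lambda^\sigma(\log(I-\Delta))^\gamma\omega$. Their global regularity theorem is for $\sigma=0$, and they left the case $\sigma>0$ open. We show that the restriction to $\sigma=0$ cannot be relaxed. For every $0<\sigma<1$ and $\gamma\ge0$ the system is locally well posed in the corresponding critical Besov space, and there are arbitrarily small, compactly supported data in that space whose solutions blow up in finite time. The fluid starts from rest, and there is no force and no boundary. The same result holds for the classical Boussinesq equations with viscosity $\Lambda^\alpha$ for every $0<\alpha<1$. The exponent $\alpha=1$ in the theorem of Hmidi, Keraani and Rousset is therefore sharp in critical spaces.
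\end{abstract}

\maketitle

\section{Introduction}

This paper studies singularity formation for the system
\begin{equation}\label{GB}
\left\{
\begin{array}{l}
\p_t\omega+u\cdot\nabla\omega+\Lambda^\alpha\omega=\p_1\theta,\\
u=\nabla^\perp\psi,\qquad \Delta\psi=\Lambda^\sigma(\log(I-\Delta))^\gamma\omega,\\
\p_t\theta+u\cdot\nabla\theta=0
\end{array}
\right.
\end{equation}
on $\mathbb R^2$, where $\nabla^\perp=(-\p_2,\p_1)$ and $\Lambda=(-\Delta)^{1/2}$. We assume throughout that
\begin{equation}\label{range}
0<\alpha\le1,\qquad 0\le\sigma<\alpha,\qquad\gamma\ge0,\qquad s:=1+\sigma-\alpha>0.
\end{equation}
Thus $0<s<1$ and $\sigma\le s$. The choice $\alpha=1$, $0<\sigma<1$ gives the model of Chae and Wu \cite{CW}. The choice $\sigma=\gamma=0$, $0<\alpha<1$ gives the classical Boussinesq equations with fractional viscosity and no thermal diffusion.

For the classical equations, global regularity with $\alpha=2$ is due to Chae \cite{Ch} and to Hou and Li \cite{HL}. Hmidi, Keraani and Rousset \cite{HKR} reached $\alpha=1$, with temperature in $L^2\cap B^0_{\infty,1}$. Theorem 1.1 of \cite{CW} states global regularity for $\alpha=1$, $\sigma=0$ and $\gamma\ge0$, with data in the logarithmic Besov space $B^{0,\gamma}_{\infty,1}$. For small $\sigma>0$ that paper obtains global Lebesgue bounds on $\omega$ and leaves open whether the theorem persists. Later global results with weaker viscosity or a more singular velocity use thermal diffusion \cite{JMWZ,KRTW,SW}. The recent work \cite{LWXY} treats diffusion $\Lambda^{1-\alpha}\theta$ for $\alpha>(\sqrt{57}-5)/4$.

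Blow-up is known for the inviscid equations, with a boundary \cite{CH} and, for H\"older data, in the plane \cite{EP}. For the incompressible porous media (IPM) equation it was obtained with a smooth force in \cite{CM,ABC}, and recently without force by Zheng \cite{Zh} and Dai \cite{Dai}. We know of no earlier blow-up result for \eqref{GB} in the range \eqref{range}.

At high frequencies $\omega$ behaves like $\Lambda^{-\alpha}\p_1\theta$. The critical spaces, which just make $u$ Lipschitz, are therefore $B^{\sigma,\gamma}_{\infty,1}$ for $\omega$ and $B^{s,\gamma}_{\infty,1}$ for $\theta$ (see the Appendix). At $\alpha=1$, $\sigma=0$ these are the spaces of \cite{CW}. Our main theorem shows that global regularity fails in them as soon as $s>0$.

\begin{thm}\label{main}
Assume \eqref{range}. There is a constant $C_*$ with the following property. For every $T>0$ there is a function $\theta_0$, supported in the unit disc and smooth away from the origin, such that
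$$
\|\theta_0\|_{B^{s,\gamma}_{\infty,1}}\le C_*/T,
$$
and the unique solution of \eqref{GB} with data $(\omega_0,\theta_0)=(0,\theta_0)$ has lifespan $T^*\in(0,T]$ and satisfies
$$
\int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
$$
\end{thm}

The solution is the one given by the next theorem. Let $v=\nabla^\perp\Delta^{-1}\omega$ be the quasi-velocity of \cite{CW}. Let $E$ be the space of pairs $(\omega,\theta)$ with
$$
\omega\in B^{\sigma,\gamma}_{\infty,1},\qquad v\in B^{\sigma,\gamma}_{2,1},\qquad\theta\in B^{s,\gamma}_{\infty,1}\cap L^2.
$$

\begin{thm}\label{local}
Assume \eqref{range}. For data in $E$, \eqref{GB} has a unique maximal solution $(\omega,\theta)\in C([0,T^*);E)$, and $u\in C([0,T^*);W^{1,\infty})$. If $T^*<\infty$, then $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=\infty$.
\end{thm}

The data in Theorem \ref{main} satisfy all the hypotheses of \cite[Theorem 1.1]{CW}, and they have the additional regularity that $\sigma>0$ requires. So the question left in \cite{CW} has a negative answer for every $\sigma\in(0,1)$, even for small data. When $\gamma=0$, Theorem \ref{main} and \cite{HKR} give a complete classification. Among all $0<\alpha\le1$ and $0\le\sigma<\alpha$, the problem is globally well posed in the critical space exactly when $(\alpha,\sigma)=(1,0)$.

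Two qualifications are in order. First, our $\theta_0$ is not claimed to be smooth at the origin, and blow-up from $C^\infty$ data remains open. Second, we state the classification only for $\gamma=0$ because we could not verify one step of \cite{CW}. The proof of Lemma 4.5 in its arXiv version uses the embedding $B^{0,\gamma}_{p,1}\hookrightarrow B^{0,1+\gamma}_{p,\infty}$, which fails for lacunary series. Nothing below relies on that lemma.

The function $\theta_0$ is a sum of smooth layers on widely separated scales, all centered at a hyperbolic stagnation point. At its own scale, each layer obeys the fractional Stokes-transport equation studied by Cobb \cite{Co}, with an added linear strain due to the larger layers. A layer consists of an unstable stratification and a ripple, whose growth adds to the strain. If the larger layers compress it vertically by a factor $L$, it evolves $L^s$ times faster. Its cost in the critical norm is therefore $L^{-s}$, up to losses that we keep smaller than this gain. The costs are summable, while $L$ tends to infinity.

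The main difficulty is that the ripple must be a long wave, and the harmonics of a long wave are more unstable than the wave itself. We therefore prescribe the layer at the final time and solve the nonlinear equation backward. In that direction the stratification is stable.

Several ingredients come from earlier work. Cascades of separated layers were developed in \cite{CMZ,CM}, and the insertion of small scales in critical spaces is in the spirit of Bourgain and Li \cite{BL}. The Rayleigh--Taylor instability drives the singularities in \cite{EP,CM,Zh}. Zheng \cite{Zh} also selects part of each layer by a backward problem, in his case a linear one. Our backward decay estimate is related to the stability theory of Elgindi \cite{El}, and the variable $G_j$ of Section \ref{s:insert} is the combined quantity of \cite{HKR}. The IPM constructions use that the growth rate of a wave on a given gradient is independent of its wavelength. Here that rate decays like $|\xi|^{s-1}$, so a different amplification scheme is needed.

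Section \ref{s:local} proves Theorem \ref{local} and a continuity property. Section \ref{s:insert} shows how to insert a layer into a solution of \eqref{GB}. Section \ref{s:layer} constructs the layers, and Section \ref{s:proof} proves Theorem \ref{main}. We write
$$
\|f\|_{a,p}=\|f\|_{B^{a,\gamma}_{p,1}},\qquad \|f\|_p=\|f\|_{L^p},\qquad w_j=2^{j\sigma}(2+j)^\gamma .
$$

\section{Local existence, uniqueness and continuity}\label{s:local}

This section proves Theorem \ref{local}. Constants may depend on an upper bound for the length of the time interval. By Bernstein's inequality,
\begin{equation}\label{ubd}
\|u\|_2\le C\|v\|_{\sigma,2},\qquad
\|u\|_{W^{1,\infty}}\le C(\|\omega\|_{\sigma,\infty}+\|v\|_{\sigma,2}),
\end{equation}
and $\|\nabla\Delta_ju\|_\infty\le Cw_j\|\Delta_j\omega\|_\infty$ for $j\ge0$.

By the \emph{linear system} we mean the first and last equations of \eqref{GB}, with a prescribed divergence-free $u\in L^\infty(0,T;L^2\cap W^{1,\infty})$. For data in $E$ it is solved by regularization, using the following estimates.

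\begin{lemma}\label{lin}
{\rm(i)} Let $M=\int_0^T\|\nabla u\|_\infty dt$ and $0\le\epsilon<1-s$. A solution of the linear system satisfies
$$
\sum_{j\ge-1}2^{j\epsilon}w_j\sup_{[0,T]}\Big(\|\Delta_j\omega\|_\infty+2^{j(1-\alpha)}\|\Delta_j\theta\|_\infty\Big)
\le Ce^{CM}\big(\|\omega_0\|_{\sigma+\epsilon,\infty}+\|\theta_0\|_{s+\epsilon,\infty}\big).
$$
{\rm(ii)} Let $(\omega^1,\theta^1)$ and $(\omega^2,\theta^2)$ solve the linear system with velocities $u^1$ and $u^2$, and let $\delta$ denote differences. Suppose that $\|u^1\|_{W^{1,\infty}}+\|\omega^2\|_{\sigma,\infty}+\|\theta^2\|_{s,\infty}\le K$ on $[0,T]$. Then, with $\ell(t)=\log(e+1/t)$,
$$
\|\delta v(t)\|_{\sigma,2}\le C_K\Big(\|\delta v_0\|_{\sigma,2}+\|\delta\theta_0\|_2
+\int_0^t\ell(t-\tau)\big(\|\delta v\|_{\sigma,2}+\|\delta u\|_2\big)d\tau\Big).
$$
\end{lemma}

\begin{proof}
(i) Let $\theta_j^*(t)$ and $\omega_j^*(t)$ be the suprema of $\|\Delta_j\theta\|_\infty$ and $\|\Delta_j\omega\|_\infty$ over $[0,t]$. By \eqref{comm} and \eqref{decay},
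\begin{align*}
\theta_j^*(t)&\le\theta_j^*(0)+C\int_0^t\|\nabla u\|_\infty\sum_k2^{-|j-k|}\theta_k^*\,d\tau,\\
\omega_j^*(t)&\le C\omega_j^*(0)+C2^{j(1-\alpha)}\theta_j^*(t)+C\int_0^t\|\nabla u\|_\infty\sum_k2^{-|j-k|}\omega_k^*\,d\tau .
\end{align*}
Since $\sigma+\epsilon\le s+\epsilon<1$, we can sum with the stated weights and apply Gronwall's inequality.

(ii) We have $\p_t\delta\theta+u^1\cdot\nabla\delta\theta=-\delta u\cdot\nabla\theta^2$. As $0<s<1$, \eqref{prod} gives $\|\delta u\cdot\nabla\theta^2\|_{s-1,2}\le CK\|\delta u\|_2$. Set
$$
d_j(t)=2^{-j\alpha}w_j\sup_{[0,t]}\|\Delta_j\delta\theta\|_2 .
$$
Since $\sigma-\alpha=s-1\in(-1,0)$, the argument of (i) yields
$$
\sum_jd_j(t)\le C_K\Big(\|\delta\theta_0\|_2+\int_0^t\|\delta u\|_2\,d\tau\Big).
$$
The sequence $w_j$ is nondecreasing and $\sigma<1$. Hence \eqref{comm} and \eqref{prod} give
$$
\|[u^1\cdot\nabla,\Delta_j]\delta\omega\|_2+\|\Delta_j(\delta u\cdot\nabla\omega^2)\|_2\le CK2^jw_j^{-1}\big(\|\delta v\|_{\sigma,2}+\|\delta u\|_2\big).
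$$
For $j\ge0$, \eqref{decay} then implies
\begin{align*}
w_j\|\Delta_j\delta v(t)\|_2\le{}& Cw_j\|\Delta_j\delta v_0\|_2+Cd_j(t)\\
&+CK\int_0^te^{-c2^{j\alpha}(t-\tau)}\big(\|\delta v\|_{\sigma,2}+\|\delta u\|_2\big)d\tau .
\end{align*}
The same bound holds for $j=-1$. Indeed,
$$
(\p_t+\Lambda^\alpha)\delta v=\nabla^\perp\Delta^{-1}\big(\p_1\delta\theta-\nabla\cdot(u^1\delta\omega+\delta u\,\omega^2)\big),
$$
and $\|\Delta_{-1}(u^1\delta\omega)\|_2\le C\|u^1\|_{W^{1,\infty}}\|\delta v\|_2$ because $\delta\omega=\nabla^\perp\cdot\delta v$. We now sum over $j$, using $\sum_je^{-c2^{j\alpha}t}\le C\ell(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Consider the set of divergence-free $v$ with $\|\omega\|_{\sigma,\infty}+\|v\|_{\sigma,2}\le\mathcal N$ on $[0,T_0]$. It is complete in $L^\infty(0,T_0;B^{\sigma,\gamma}_{2,1})$. Map $v$ to the quasi-velocity of the solution of the linear system with $u=\Lambda^\sigma(\log(I-\Delta))^\gamma v$.

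Apply (i), and then (ii) with $u^1=0$ and $(\omega^1,\theta^1)=0$. These show that the set is preserved if $\mathcal N$ is large and $T_0$ is small, both in terms of the norm of the data in $E$. By (ii), the map is a contraction after $T_0$ is decreased. The proof of the lemma bounds the sums over $j$ of the suprema in time, so the fixed point is continuous in $E$.

Gronwall's inequality applies to the kernel $\ell$, since $\int_0^Te^{-\beta t}\ell(t)dt\to0$ as $\beta\to\infty$. For two solutions of \eqref{GB}, (ii) and \eqref{ubd} therefore give
\begin{equation}\label{stab}
\sup_{[0,T]}\|\delta v\|_{\sigma,2}\le C_K\big(\|\delta v_0\|_{\sigma,2}+\|\delta\theta_0\|_2\big).
\end{equation}
This proves uniqueness. Finally, (i) and \eqref{stab}, with the zero solution as the first solution, give
\begin{equation}\label{apriori}
\sup_{[0,T]}\|(\omega,\theta)\|_E\le C\big(T,M,\|(\omega_0,\theta_0)\|_E\big),\qquad M=\int_0^T\|\nabla u\|_\infty dt.
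\end{equation}
The continuation criterion follows.
\end{proof}

From now on $\omega_0=0$, and $T^*(\theta_0)$ denotes the lifespan.

\begin{lemma}\label{cont}
Let $\theta_0^n\to\theta_0$ in $B^{s,\gamma}_{\infty,1}\cap L^2$, and let $T<T^*(\theta_0)$. For large $n$ we have $T<T^*(\theta_0^n)$, and $\int_0^T\|\nabla u^n\|_\infty dt$ is bounded.
\end{lemma}

\begin{proof}
Let $M=1+\int_0^T\|\nabla u\|_\infty dt$. Let $T_n\le T$ be the largest time with $\int_0^{T_n}\|\nabla u^n\|_\infty dt\le M$. By Theorem \ref{local}, $T_n<T^*(\theta_0^n)$. By \eqref{apriori} and \eqref{stab}, $\nabla S_J(u^n-u)\to0$ uniformly on $\mathbb R^2\times[0,T_n]$ for each $J$.

Split $\theta_0^n=S_I\theta_0+(\theta_0^n-S_I\theta_0)$ in the linear system with velocity $u^n$. Apply Lemma \ref{lin}(i) with some $\epsilon>0$ to the first part and with $\epsilon=0$ to the second. This gives
$$
\sup_{[0,T_n]}\sum_{j\ge J}\|\nabla\Delta_ju^n\|_\infty\le C_I2^{-\epsilon J}+C\|\theta_0^n-S_I\theta_0\|_{s,\infty}.
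$$
Let $n$, then $J$, then $I$ tend to infinity. We obtain $\sup_{[0,T_n]}\|\nabla(u^n-u)\|_\infty\to0$. Hence $T_n=T$ for large $n$.
\end{proof}

\section{Insertion of a small-scale layer}\label{s:insert}

This section determines the effect of a perturbation of $\theta_0$ at a very small scale. We call a function \emph{symmetric} if it is even in $x_1$ and odd in $x_2$. If $\theta_0$ is symmetric, then by uniqueness $\theta$ remains symmetric and $\omega$ is odd in both variables. Consequently
$$
u(0,t)=0,\qquad\nabla u(0,t)=\operatorname{diag}(\lambda(t),-\lambda(t)).
$$
We call the continuous function $\lambda$ the \emph{strain} of the solution.

Let $\K=-\nabla^\perp\p_1\Lambda^{s-3}$. Its kernel is homogeneous of degree $-1-s$, and it is the $x_1$-derivative of a kernel of degree $-s$. A \emph{layer in the strain $\lambda$} on $[0,T]$ is a symmetric solution of
\begin{equation}\label{red}
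\p_t\Theta+\big(\lambda(t)(x_1,-x_2)+\K\Theta\big)\cdot\nabla\Theta=0
\end{equation}
that is supported in a fixed ball and has bounded spatial derivatives of all orders. Its \emph{gain} is
$$
\Gamma(t)=\int_0^t\p_1(\K\Theta)_1(0,\tau)\,d\tau .
$$

\begin{thm}\label{glue}
Let $\theta_0\in C_c^\infty$ be symmetric, let $T<T^*(\theta_0)$, and let $\lambda$ be the strain of the solution. Let $\Theta$ be a layer in this strain on $[0,T]$. For $0<r\le1/2$ set
$$
\theta_0^r=\theta_0+c_r\Theta(\cdot/r,0),\qquad c_r=r^s(\log r^{-2})^{-\gamma}.
$$
Then
\begin{equation}\label{cost}
\|\theta_0^r-\theta_0\|_{s,\infty}\le C\|\Theta(\cdot,0)\|_{W^{1,\infty}},
\end{equation}
where $C$ depends only on $s$ and $\gamma$. For small $r$ we have $T<T^*(\theta_0^r)$. As $r\to0$, the corresponding strains satisfy $\int_0^t(\lambda^r-\lambda)d\tau\to\Gamma(t)$ uniformly on $[0,T]$.
\end{thm}

\begin{proof}
The bound \eqref{cost} follows by summing
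$$
\|\Delta_j(\Theta(\cdot/r,0))\|_\infty\le C\min\{1,(2^jr)^{-1}\}\|\Theta(\cdot,0)\|_{W^{1,\infty}}.
$$
Let $M=1+\int_0^T(\|\nabla u\|_\infty+\|\nabla\K\Theta\|_\infty)dt$. Let $T_r\le T$ be the largest time with $\int_0^{T_r}\|\nabla u^r\|_\infty dt\le M$. We work on $[0,T_r]$, with constants independent of $r$. By \eqref{apriori}, $(\omega^r,\theta^r)$ is bounded in $E$ and $u^r$ is bounded in $W^{1,\infty}$.

Write $\theta^r=\theta^{\rm out}+\theta^{\rm in}$, where the two terms are the transports by $u^r$ of $\theta_0$ and $\theta_0^r-\theta_0$. Put $\theta^{\rm in}=c_r\Theta^r(x/r,t)$. The flow of $u^r$ is uniformly bi-Lipschitz and fixes the origin. So $\theta^{\rm out}$ and $\Theta^r$ are bounded in $W^{1,\infty}$, and $\Theta^r$ is supported in a fixed ball. Define
$$
\bar u^r=u^r-(\log(I-\Delta))^\gamma\K\theta^{\rm in}.
$$

We first prove that
\begin{equation}\label{outer}
\int_0^{T_r}\|\nabla(\bar u^r-u)\|_\infty\,dt\to0 .
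\end{equation}
For $j\ge0$ let $\mathcal R_j=\Delta_j\Lambda^{-\alpha}\p_1$ and $G_j=\Delta_j\omega^r-\mathcal R_j\theta^r$. Then
$$
(\p_t+u^r\cdot\nabla+\Lambda^\alpha)G_j=[u^r\cdot\nabla,\Delta_j]\omega^r-[u^r\cdot\nabla,\mathcal R_j]\theta^r .
$$
By \eqref{comm} and the bound in $E$, both the right side and $G_j(0)$ are $O(w_j^{-1})$ in $L^\infty$. Thus \eqref{decay} gives $\int_0^{T_r}w_j\|G_j\|_\infty dt\le C2^{-j\alpha}$. Since
$$
\Delta_j\bar u^r=\nabla^\perp\Delta^{-1}\Lambda^\sigma(\log(I-\Delta))^\gamma\big(G_j+\mathcal R_j\theta^{\rm out}\big),
$$
we obtain the summable bound
$$
\int_0^{T_r}\|\nabla\Delta_j\bar u^r\|_\infty dt\le C\big(2^{-j\alpha}+2^{j(s-1)}(2+j)^\gamma\big).
$$
For each fixed $J$, $\nabla S_J(\bar u^r-u)\to0$ uniformly, by \eqref{stab} and $\|\theta^{\rm in}\|_2\to0$. This proves \eqref{outer}.

We next rescale. We have $u^r(rx,t)/r=\bar u^r(rx,t)/r+\K^r\Theta^r(x,t)$, where
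$$
\K^r=m_r(D)\K,\qquad m_r(\xi)=\Big(\frac{\log(1+|\xi|^2/r^2)}{\log r^{-2}}\Big)^\gamma .
$$
On the annulus $|\xi|\sim2^j$, $j\in\mathbb Z$, the functions $|\xi|^{|\beta|}\p^\beta m_r$ are $O((1+|j|)^\gamma)$, and $m_r\to1$ smoothly. The homogeneous dyadic blocks of $\Theta^r$ are $O(\min\{2^{2j},2^{-j}\})$ in $L^\infty$. Hence $(\K^r-\K)\Theta^r\to0$ in $W^{1,\infty}$, uniformly in time.

By symmetry, $\bar u^r(0,t)=0$. So \eqref{outer} and the continuity of $\nabla u$ imply that $\bar u^r(rx,t)/r\to\lambda(t)(x_1,-x_2)$ in $L^1_tL^\infty_{\rm loc}$. The difference $W=\Theta^r-\Theta$ is transported by $u^r(rx,t)/r$ with source
$$
-\big(\K W+e^r\big)\cdot\nabla\Theta,\qquad e^r\to0\ \text{ in }L^1_tL^\infty_{\rm loc},
$$
and $W(0)=0$. Because $W$ is supported in a fixed ball,
$$
\|\K W\|_\infty\le C\|W\|_\infty,\qquad\|\nabla\K W\|_\infty\le C\|W\|_\infty^{1-s}\|\nabla W\|_\infty^s .
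$$
Gronwall's inequality gives $W\to0$ uniformly, and then $\nabla\K^r\Theta^r\to\nabla\K\Theta$ uniformly. Together with \eqref{outer}, this yields $\int_0^{T_r}\|\nabla u^r\|_\infty dt\le M-1+o(1)$. Hence $T_r=T$ for small $r$. Evaluating the same limits at the origin gives the assertion on $\lambda^r$.
\end{proof}

\section{Construction of the layers}\label{s:layer}

This section constructs a layer with a prescribed positive gain and a small initial norm. We normalize the time interval to $[0,1]$. Fix an integer $l\ge120/s$, and let $C_0=e^8(1+e^8)^{3/2}$.

\begin{thm}\label{layer}
There is $R_0=R_0(s,l)$ such that the following holds for $R\ge R_0$. Put
$$
\eta=R^{-60},\qquad Q=R^{1/l},\qquad t_*=1-Q/R .
$$
Let $V\in C^1[0,1]$ with $V(0)=0$, and suppose that $L=e^V$ satisfies
\begin{equation}\label{hyp}
L(t)\le e^2L(t')\ \ (t\le t'),\qquad L(1)\le R^{2l},\qquad L(1)\le R^2L(t_*).
\end{equation}
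Then there are a layer $\Theta$ in the strain $V'$ and a nondecreasing function $a:[0,1]\to(0,1]$ such that
\begin{gather}
1-a(t)\le C_0R(1-t),\label{ashape}\\
\|\Theta(\cdot,0)\|_{W^{1,\infty}}\le R^{51}L(1)^{-s},\qquad
\sup_{[0,1]}|\Gamma-\eta a|\le\frac{\eta}{2R}.\label{concl}
\end{gather}
\end{thm}

The proof occupies four subsections. In the first three, constants depend only on $s$ and $l$, and $R$ is taken large without further mention.

\subsection{Change of variables and choice of parameters}

Let $k=L(t_*)^2$ and $\kappa(t)=k/L(t)^2$. With an amplitude $b>0$ to be chosen, set
$$
y=kx_1/L(t),\qquad z=L(t)x_2,\qquad\Theta=b\,\vartheta(y,z,t).
$$
Then \eqref{red} becomes
\begin{equation}\label{yz}
\p_t\vartheta+\{\Psi,\vartheta\}=0,\qquad
\Psi=-bL^s\kappa^2(-\kappa^2\p_y^2-\p_z^2)^{\frac{s-3}2}\p_y\vartheta,
\end{equation}
where $\{\Psi,\vartheta\}=\Psi_y\vartheta_z-\Psi_z\vartheta_y$. The gain is $\Gamma(t)=-\int_0^t\Psi_{yz}(0,0,\tau)d\tau$.

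The velocity in \eqref{yz} is $K_t*\vartheta$, for a kernel $K_t$ bounded by a multiple of $|(y,z)|^{-1-s}$. Its integral over any horizontal strip of width $d$ is $O(d^{1-s})$. We may therefore solve \eqref{yz} for functions that have bounded derivatives and are supported in a horizontal strip. For such functions, $K_t*$ is bounded on every $C^n$. The width of the strip grows at a rate $O(d^{1-s})$, so it stays bounded on $[0,1]$.

The usual iteration for transport equations gives local existence and uniqueness in this class, in both time directions. The solution continues as long as $\|\nabla\vartheta\|_\infty$ is bounded, and such a bound controls all higher derivatives. Symmetry and periodicity in $y$ are preserved. Functions of $z$ alone generate no velocity.

On functions of period $2\pi$ in $y$ we have $\Psi_y=\M\vartheta$. Here $\M\ge0$ has the symbol
$$
\mu_t(n,\zeta)=bL^s\kappa^2n^2(\kappa^2n^2+\zeta^2)^{\frac{s-3}2}\quad(n\ne0),\qquad\mu_t(0,\zeta)=0 .
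$$
Let $A(t)=\mu_t(1,1)=bk^2L^{s-4}(1+\kappa^2)^{(s-3)/2}$. By \eqref{hyp},
\begin{equation}\label{kap}
e^{-4}R^{-4}\le\kappa\le e^8R^{4l}\ \text{ on }[0,1],\qquad\kappa\le e^4\ \text{ on }[t_*,1].
\end{equation}
It follows that $A(t')\le C_0A(t)$ for $t_*\le t\le t'\le1$. We choose $b$ and define $a$ by
$$
\int_{1-1/R}^1A\,dt=1,\qquad a(t)=\exp\Big(-\int_t^1A\,d\tau\Big).
$$
Comparing averages of $A$, we find
\begin{equation}\label{Abd}
A(1)\le C_0R,\qquad A\ge R/C_0\ \text{ on }[t_*,1-1/R],
\end{equation}
and $\int_t^1A\le C_0R(1-t)$ for $t\ge1-1/R$. This proves \eqref{ashape}, which is trivial for earlier $t$. It also gives $a(0)\le e^{-(Q-1)/C_0}\le R^{-2}$.

From $A(1)\le C_0R$, \eqref{hyp} and \eqref{kap} we get, on $[0,1]$,
\begin{equation}\label{bbd}
bL^s\le CR^9,\qquad bL^s(\kappa^{s-1}+\kappa^{s-2})\le R^{18}.
\end{equation}
In particular $\mu_t\le R^{18}$ and $|\p_\zeta\mu_t|\le CR^{18}$. If $\vartheta$ is the sum of a function of $z$ and a periodic function $\rho$, then in the Sobolev spaces on $\mathbb T\times\mathbb R$,
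\begin{equation}\label{Psi}
\begin{gathered}
\|\Psi_y\|_{H^p}\le R^{18}\|\rho\|_{H^p},\qquad\|\Psi_z\|_{H^p}\le R^{18}\|\rho\|_{H^{p+1}},\\
\|\Psi_z\|_{H^p}\le bL^s\kappa^s\|\rho\|_{H^p}.
\end{gathered}
\end{equation}

\subsection{Backward bounds for periodic solutions}

Fix a smooth even function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Write $\chi_d=\chi(\cdot/d)$. Set
\begin{gather*}
h=R^{40},\qquad H=R^{41},\qquad m=24l^2+3,\\
f(z)=-\chi_{H^2}(z)\int_0^z\chi_H^2,\qquad\rho_1(y,z)=-\eta\chi_h(z)\cos y\sin z .
\end{gather*}
Then $|f|\le2H$. Moreover $N:=-f'=\chi_H^2+\tilde N$, where $\|\tilde N\|_{C^m}\le C/H$, and $N=1$ on $[-H,H]$. For $\vartheta=f+\rho$, equation \eqref{yz} reads
\begin{equation}\label{rho}
-\p_t\rho=-N\M\rho+\{\Psi,\rho\}.
\end{equation}
We write $\bar\rho$ for the mean of $\rho$ in $y$, and $\rho_{\ne}=\rho-\bar\rho$.

\begin{prop}\label{back}
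For each $\xi\in[0,1]$, the solution of \eqref{rho} with $\rho(1)=\xi\rho_1$ exists on $[0,1]$. It satisfies
$$
\sup_{[0,1]}\|\rho\|_{H^m}\le CR^{-40},\qquad\sup_{[0,t_*]}\|\rho_{\ne}\|_{H^3}\le CR^{-6l}.
$$
\end{prop}

The proof uses the fact that $N\M$ is almost nonnegative.

\begin{lemma}\label{gar}
Let $\varpi=1$ or $\varpi=(1+z^2/h^2)^{m/2}$. Then
\begin{equation}\label{g1}
\langle N\M g,\varpi^2g\rangle\ge\langle\M(\chi_H\varpi g),\chi_H\varpi g\rangle-CR^{-22}\|\varpi g\|_2^2 .
\end{equation}
Moreover, for integers $0\le p\le m$,
\begin{equation}\label{g2}
\langle N\M g,g\rangle_{H^p}\ge-CR^{-22}\|g\|_{H^p}^2 .
\end{equation}
\end{lemma}

\begin{proof}
On the mode $n\ne0$, $\M$ is convolution in $z$ with $bL^s\nu^s\mathcal G(\nu z)$, where $\nu=\kappa|n|$. Here $\mathcal G$ is the Bessel kernel with Fourier transform $(1+\zeta^2)^{(s-3)/2}$, which is bounded and decays exponentially. The function $\phi=\chi_H\varpi$ satisfies
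$$
|\phi(z)-\phi(z')|\le Ch^{-1}|z-z'|\,(1+|z-z'|/h)^m\varpi(z').
$$
Since $\nu h\ge1$, Young's inequality and \eqref{bbd} give
$$
\|[\phi,\M]g\|_2\le CR^{18}h^{-1}\|\varpi g\|_2,\qquad\|\varpi\M g\|_2\le CR^{18}\|\varpi g\|_2 .
$$
These bounds and $N=\chi_H^2+\tilde N$ prove \eqref{g1}. For \eqref{g2}, apply \eqref{g1} with $\varpi=1$ to the derivatives of $g$. The terms in which a derivative falls on $N$ carry a factor $O(1/H)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{back}]
Let $\varpi=(1+z^2/h^2)^{m/2}$. Note that
$$
\|\rho_1\|_{H^m}+\|\varpi\rho_1\|_2\le C\eta h^{1/2}=CR^{-40}.
$$
We work on an interval $[t_0,1]$ on which $\|\rho\|_{H^m}\le R^{-39}$, and we improve this bound.

\emph{Step 1: localization in $z$.} Pair \eqref{rho} with $\varpi^2\rho$. The transport term is at most $Ch^{-1}\|\Psi_y\|_\infty\|\varpi\rho\|_2^2$. By \eqref{Psi} and \eqref{g1}, $-\frac d{dt}\|\varpi\rho\|_2^2\le\|\varpi\rho\|_2^2$. Hence $\|\varpi\rho\|_2\le1$, and
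\begin{equation}\label{tail}
\|\rho\|_{L^2(|z|\ge H)}\le R^{-m}.
\end{equation}

\emph{Step 2: decay of $\rho_{\ne}$.} Let $X=\|\rho_{\ne}\|_2^2$ and $g=\chi_H\rho_{\ne}$. Since $\langle\{\Psi,\rho_{\ne}\},\rho_{\ne}\rangle=0$, \eqref{g1} and $\|\bar\rho_z\|_\infty\le CR^{-39}$ give
\begin{equation}\label{X}
-\tfrac12X'=-\langle(N-\bar\rho_z)\M\rho_{\ne},\rho_{\ne}\rangle\le-\langle\M g,g\rangle+X .
\end{equation}
Let $J=Q^{1/4}$. For $1\le|n|\le J$ and $|\zeta|\le J$ we have $\mu_t(n,\zeta)\ge J^{-3}A(t)$. The function $g$ has zero mean in $y$ and $\|g\|_{H^m}\le1$. By \eqref{tail}, $\|g\|_2^2\ge X-J^{-2m}$. So \eqref{Abd} shows that, for $t\in[t_*,1-1/R]$,
$$
\langle\M g,g\rangle\ge\beta\big(X-2J^{-2m}\big),\qquad\beta=RJ^{-3}/C_0\ge2 .
$$
On this interval we therefore have $-X'\le-\beta X+4\beta J^{-2m}$. If $t_0\le t_*$, it follows that
$$
X(t_*)\le e^{-J/(2C_0)}+4J^{-2m}\le5J^{-2m}.
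$$
By \eqref{X}, $X\le CJ^{-2m}$ on $[t_0,t_*]$. Interpolation with the $H^m$ bound gives
\begin{equation}\label{small}
\|\rho_{\ne}\|_{H^3}\le CJ^{-(m-3)}=CR^{-6l}\quad\text{on }[t_0,t_*].
\end{equation}

\emph{Step 3: the $H^m$ norm.} Differentiate \eqref{rho} up to $m$ times. The linear term is controlled by \eqref{g2}. The term in which all derivatives of the bracket fall on $\rho$ integrates to zero.

Every other term but one is at most $CR^{18}\|\rho\|_{H^m}^2$ in $L^2$, by the first line of \eqref{Psi} and the embedding $H^2\subset L^\infty$. The exception is $(\nabla^m\Psi_z)\rho_y$, for which we use the second line of \eqref{Psi}. Thus
$$
-\frac d{dt}\|\rho\|_{H^m}\le C\big(R^{-21}+bL^s\kappa^s\|\rho_y\|_\infty\big)\|\rho\|_{H^m}.
$$
By \eqref{kap} and \eqref{bbd}, $bL^s\kappa^s\|\rho_y\|_\infty\le CR^{-30}$ for $t\ge t_*$. For $t\le t_*$, \eqref{small} bounds the same quantity by $CR^{9+4l-6l}$. Hence $\|\rho\|_{H^m}\le CR^{-40}$ on $[t_0,1]$. By continuity the solution reaches $t=0$, and both bounds hold.
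\end{proof}

\subsection{The gain of the periodic solution}

Take $\xi=1$, and let $\tilde\rho=\rho-a(t)\rho_1$. Since $a'=Aa$ and $N\rho_1=\rho_1$,
$$
-\p_t\tilde\rho=-N\M\tilde\rho+\{\Psi,\rho\}-aN(\M-A)\rho_1,\qquad\tilde\rho(1)=0 .
$$
Proposition \ref{back} and \eqref{Psi} give $\|\{\Psi,\rho\}\|_{H^3}\le CR^{18-80}=C\eta R^{-2}$.

The Fourier transform of $\rho_1$ lives on $n=\pm1$ and is a combination of the functions $\eta h\hat\chi(h(\zeta\mp1))$. The symbol $\mu_t$ is even in each variable, and $|\p_\zeta\mu_t|\le CR^{18}$. Plancherel's identity therefore gives
$$
\|(\M-A)\rho_1\|_{H^3}\le CR^{18}\eta h^{-1/2}=C\eta R^{-2}.
$$
By \eqref{g2}, $\|\tilde\rho\|_{H^3}\le C\eta R^{-2}$, and so
$$
-\vartheta_z(0,0,t)=1+\eta a(t)+O(\eta R^{-2}).
$$
Differentiating \eqref{yz} in $z$ and using the symmetry, we find $\p_t\vartheta_z=-\Psi_{yz}\vartheta_z$ at the origin. Since $a(0)\le R^{-2}$,
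\begin{equation}\label{gain}
-\int_0^t\Psi_{yz}(0,0,\tau)d\tau=\log\frac{\vartheta_z(0,0,t)}{\vartheta_z(0,0,0)}=\eta a(t)+O(\eta R^{-2}).
\end{equation}

\subsection{Localization in the horizontal variable}

It remains to make the support compact. All parameters above are now fixed, and constants in limits as $Y\to\infty$ may depend on them. Let $\vartheta^Y$ solve \eqref{yz} backward from
$$
\vartheta^Y(y,z,1)=\chi_{2Y}(y)f(z)+\chi_Y(y)\rho_1(y,z).
$$
For $q\in\mathbb R$, let $\vartheta^{(q)}$ be the solution obtained by freezing both cutoffs at $y=q$. If $|q|\le2Y$, it is one of the solutions of Proposition \ref{back}. Otherwise it is a steady multiple of $f$. These solutions are uniformly bounded in $C^2$. Together with $\vartheta^Y$, they are supported in a strip independent of $Y$ and $q$.

The difference $W=\vartheta^Y-\vartheta^{(q)}$ satisfies
$$
\p_tW+(K_t*\vartheta^Y)\cdot\nabla W=-(K_t*W)\cdot\nabla\vartheta^{(q)} .
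$$
Let $\phi_q=(1+(y-q)^2)^{-s/4}$. The velocity $K_t*\vartheta^Y$ is uniformly bounded, and $|\nabla\phi_q|\le\phi_q$. Also $(1+|y|)^{s/2}K_t$ is integrable over horizontal strips of fixed width, uniformly in their position. Hence $\|\phi_qK_t*W\|_\infty\le C\|\phi_qW\|_\infty$. As long as $\vartheta^Y$ exists, Gronwall's inequality gives
$$
\|\phi_qW(t)\|_\infty\le C\|\phi_qW(1)\|_\infty\le CY^{-s/2}.
$$

Let $M_0$ be the supremum of $\|\nabla\vartheta^{(q)}\|_\infty$ over all $q$, $Y$ and $t$. On any interval $[t_0,1]$ where $\|\nabla\vartheta^Y\|_\infty\le M_0+1$, the solution $\vartheta^Y$ is bounded in $C^2$ uniformly in $Y$. By interpolation, for each fixed $D$,
\begin{equation}\label{loc}
\sup_{q}\ \sup_{t\in[t_0,1]}\|\vartheta^Y-\vartheta^{(q)}\|_{C^1(|y-q|\le D)}\to0\qquad(Y\to\infty).
\end{equation}
In particular $\|\nabla\vartheta^Y\|_\infty\le M_0+o(1)$. So for large $Y$ the solution exists on $[0,1]$, and \eqref{loc} holds with $t_0=0$.

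The solution $\vartheta^Y$ is symmetric. It has compact support because its velocity is bounded. Thus $\Theta=b\vartheta^Y$ is a layer. By \eqref{loc} with $q=0$ and the integrability of $K_t$ on strips, its gain converges uniformly to the left side of \eqref{gain}. This gives the second bound in \eqref{concl} for large $Y$.

Finally, $\Theta(x,0)=b\vartheta^Y(kx_1,x_2,0)$, and $k\le e^4R^{4l}$. At $t=0$, Proposition \ref{back} gives
$$
|\vartheta^{(q)}|+|\p_z\vartheta^{(q)}|+k|\p_y\vartheta^{(q)}|\le CH,
$$
with $C$ depending only on $s$ and $l$. By \eqref{loc} and \eqref{bbd}, for large $Y$,
$$
\|\Theta(\cdot,0)\|_{W^{1,\infty}}\le CbH\le CR^{50}L(1)^{-s}.
$$
This finishes the proof of Theorem \ref{layer}.

\section{Finite-time blow-up}\label{s:proof}

This section iterates Theorems \ref{glue} and \ref{layer}.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T>0$. Let $j_0$ be a large integer, depending only on $s$ and $l$, with $2^{j_0}\ge\max\{R_0,2l\}$. Starting from $\theta_0^0=0$, we construct symmetric functions $\theta_0^n\in C_c^\infty$ with $T^*(\theta_0^n)>T$.

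The steps are grouped into stages $j=j_0,j_0+1,\dots$. Stage $j$ consists of $l2^{60j}$ steps, each of which uses $R=2^j$. Let $R_n$ be the value used at step $n$, and let $\eta_n=R_n^{-60}$. The numbers $\eta_n$ in each stage add up to $l$.

Let $\lambda_n$ be the strain of the solution with data $\theta_0^n$, and set
$$
V_n(t)=\int_0^{Tt}\lambda_n(\tau)\,d\tau,\qquad0\le t\le1 .
$$
The induction hypothesis is
\begin{equation}\label{ind}
\sup_{[0,1]}\Big|V_n-\sum_{i=1}^n\eta_ia_i\Big|\le\sum_{i=1}^n\frac{\eta_i}{R_i},
\end{equation}
where each $a_i:[0,1]\to(0,1]$ is nondecreasing and $1-a_i(t)\le C_0R_i(1-t)$. The right side of \eqref{ind} is at most $\sum_{j\ge j_0}l2^{-j}\le1$.

Suppose that step $n+1$ belongs to stage $j$. We check \eqref{hyp} for $V=V_n$ and $R=2^j$. The first condition follows from \eqref{ind} and the monotonicity of the $a_i$. Since $a_i(1)=1$,
\begin{equation}\label{V1}
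l(j-j_0)-1\le V_n(1)\le lj+1\le2lj\log2,
\end{equation}
and this gives the second condition. For the third, recall that $1-t_*=2^{-j}Q$ with $Q=2^{j/l}$. Then
\begin{align*}
V_n(1)-V_n(t_*)&\le2+l\sum_{i=j_0}^j\min\{1,C_02^{i-j}Q\}\\
&\le2+l\big(\log_2(C_0Q)+3\big)=j+2+l(\log_2C_0+3).
\end{align*}
Since $2\log2>1$, this is at most $2j\log2$ when $j_0$ is large.

Theorem \ref{layer} now provides $\Theta$ and $a_{n+1}$. The function $T^{-1}\Theta(x,t/T)$ is a layer in the strain $\lambda_n$ on $[0,T]$, with gain $\Gamma(t/T)$. We insert it by Theorem \ref{glue}. We take $r$ so small that:
\begin{itemize}
\item the new data $\theta_0^{n+1}$ have lifespan greater than $T$;
\item $\theta_0^{n+1}-\theta_0^n$ is supported in $\{|x|\le2^{-n}\}$;
\item $|V_{n+1}-V_n-\Gamma|\le\eta_{n+1}/(2R_{n+1})$ on $[0,1]$.
\end{itemize}
Then \eqref{ind} holds for $n+1$. By \eqref{cost}, \eqref{concl} and \eqref{V1},
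$$
\|\theta_0^{n+1}-\theta_0^n\|_{s,\infty}\le CT^{-1}2^{51j}e^{-sl(j-j_0)}.
$$
Since $sl\ge120$, summation over all steps gives
$$
\sum_n\|\theta_0^{n+1}-\theta_0^n\|_{s,\infty}\le\frac{Cl}T\sum_{j\ge j_0}2^{111j}e^{-sl(j-j_0)}=:\frac{C_*}T<\infty .
$$
The constant $C_*$ does not depend on $T$.

Hence $\theta_0^n$ converges in $B^{s,\gamma}_{\infty,1}\cap L^2$ to a function $\theta_0$ that is supported in the unit disc and has $\|\theta_0\|_{s,\infty}\le C_*/T$. The sum is locally finite away from the origin, so $\theta_0$ is smooth there. By \eqref{V1},
$$
\int_0^T\|\nabla u^n\|_\infty\,dt\ge V_n(1)\to\infty .
$$
Lemma \ref{cont} therefore excludes $T^*(\theta_0)>T$. Theorem \ref{local} gives $T^*(\theta_0)>0$ and $\int_0^{T^*}\|\nabla u\|_\infty dt=\infty$.
\end{proof}

\appendix
\section{Besov spaces and frequency-localized estimates}

This appendix fixes the notation and proves the three dyadic estimates used above. General background can be found in \cite{BCD}.

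Let $(\Delta_j)_{j\ge-1}$ be an inhomogeneous Littlewood--Paley decomposition. The block $\Delta_{-1}$ has spectrum in $\{|\xi|\le1\}$, and for $j\ge0$ the block $\Delta_j$ has spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. Put $S_J=\sum_{j<J}\Delta_j$. The space $B^{a,\gamma}_{p,1}$ has the norm
$$
\|f\|_{a,p}=\sum_{j\ge-1}2^{ja}(2+j)^\gamma\|\Delta_jf\|_p,
$$
which is equivalent to the norm used in \cite{CW}.

\begin{lemma}
Let $u$ be divergence free, and let $p\in\{2,\infty\}$. Then
\begin{align}
\|[u\cdot\nabla,\Delta_j]f\|_p&\le C\|\nabla u\|_\infty\sum_k2^{-|j-k|}\|\Delta_kf\|_p,\label{comm}\\
\|\Delta_j(u\cdot\nabla f)\|_2&\le C\|u\|_2\sum_k2^{\min\{j,k\}}\|\Delta_kf\|_\infty .\label{prod}
\end{align}
For $j\ge0$, \eqref{comm} also holds with $\Delta_j$ replaced on the left by $2^{j(\alpha-1)}\Delta_j\Lambda^{-\alpha}\p_1$.

If $g(t)\in L^2$ has the spectrum of $\Delta_j$ and solves $\p_tg+u\cdot\nabla g+\Lambda^\alpha g=F$ on $[0,T]$, then
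\begin{equation}\label{decay}
\|g(t)\|_p\le Ce^{-c2^{j\alpha}t}\|g(0)\|_p+C\int_0^te^{-c2^{j\alpha}(t-\tau)}\|F(\tau)\|_p\,d\tau ,
\end{equation}
where $C$ may depend on $T$ if $j=-1$.
\end{lemma}

\begin{proof}
Decompose $f=\sum_k\Delta_kf$, and let $\Phi_j$ be the kernel of $\Delta_j$. For $k\le j+4$, the commutator applied to $\Delta_kf$ equals
$$
\int\Phi_j(x-x')(u(x)-u(x'))\cdot\nabla\Delta_kf(x')\,dx'.
$$
Its norm is at most $C2^{k-j}\|\nabla u\|_\infty\|\Delta_kf\|_p$. For $k>j+4$ it equals $-\Delta_j\nabla\cdot(u_k\Delta_kf)$, where $u_k=\sum_{|i-k|\le3}\Delta_iu$. Its norm is then at most $C2^{j-k}\|\nabla u\|_\infty\|\Delta_kf\|_p$. This proves \eqref{comm}, and the proof of the variant is identical. For \eqref{prod}, place the derivative on $\Delta_kf$ when $k\le j$, and on $\Delta_j$ when $k>j$.

For $p=2$, \eqref{decay} is the energy estimate. For $p=\infty$ and $j=-1$ it follows from the maximum principle. For $p=\infty$ and $j\ge0$ it is the frequency-localized maximum principle of \cite{WZ}, which can be seen as follows.

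Let $\varphi\ge0$ be a Schwartz function with integral $1$ and spectrum in $\{|\xi|<1/4\}$, and set $\varphi_j=2^{2j}\varphi(2^j\cdot)$. The function $g$ vanishes at infinity. After a change of sign, we may choose $x_0$ with $g(x_0)=\|g\|_\infty$. We have $|x|^{-2-\alpha}\ge c2^{j\alpha}\varphi_j(x)$ and $\varphi_j*g=0$. The singular integral formula for $\Lambda^\alpha$ then gives
$$
\Lambda^\alpha g(x_0)\ge c2^{j\alpha}\int(g(x_0)-g(x_0-x))\varphi_j(x)\,dx=c2^{j\alpha}\|g\|_\infty .
$$
Evaluating the equation at $x_0$ and integrating in time proves \eqref{decay}.
\end{proof}

\end{document}
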